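\documentclass{amsart}

\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathfrak S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dett}{\operatorname{det}_2}

\begin{document}

\title[Resonances at Excited Ionization Thresholds]{Resonances Accumulate at the Excited Ionization Thresholds of Atoms and Molecules}
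\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A neutral atom has infinitely many bound states below its first ionization threshold. Spectroscopy and quantum defect theory indicate that the pattern repeats below the excited thresholds, with resonances in place of bound states. To our knowledge this has not been proved, even for helium. We prove it for all neutral atoms, neutral molecules and positive ions with fixed nuclei. Let $H_N$ be the Coulomb Hamiltonian of $N$ electrons and nuclei of total charge $Z>N-1$, and let $\tau$ be any discrete eigenvalue of $H_{N-1}$, of multiplicity $m$. We show that the number of resonances near $\tau$ which lie at distance at least $\eps$ from it, in any sector around the half-line $(-\infty,\tau)$, is asymptotic to $\frac1{12}m(Z-N+1)^3\eps^{-3/2}$ as $\eps\to0$. As usual, eigenvalues count as resonances. No coupling constant is assumed to be small and no symmetry is used. The proof adapts the eigenvalue-counting argument by which Colbrook and Marletta excluded spectral invisibility for dissipative barriers. It combines complex distortion through a vanishing angle, Schatten bounds for Birman--Schwinger operators, and a reverse spectral-variation estimate at a threshold. Helium is discussed as an example.
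\end{abstract}

\maketitle

\section{Introduction}

An electron far from a positive ion sees a point charge, whatever state the ion is in. When the ion is in its ground state, the result is a Rydberg series: infinitely many bound states converging to the bottom of the essential spectrum. Kato \cite{Kato} proved that these states exist for helium, and Zhislin \cite{Zhislin} did so for all neutral atoms and positive ions. The asymptotics of their counting function are also known; see \cite{Ivrii}. These results rest on the min--max principle.

When the ion is in an excited state, the same picture predicts another series, this time inside the continuous spectrum. The ion can now drop to a lower level and eject the outer electron, so the states should be resonances. Madden and Codling \cite{MaddenCodling} observed such series in helium in 1963. They are the subject of multichannel quantum defect theory \cite{Seaton}, and \cite{TRR} reviews the large physical literature on the two-electron case.

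The mathematical meaning of a resonance is settled. Resonances are the discrete eigenvalues of a complex deformation of the Hamiltonian, introduced for many-body systems by Balslev and Combes \cite{BalslevCombes} and adapted to molecules by Hunziker \cite{Hunziker}. The deformed operator is not self-adjoint, however. Trial functions no longer prove that it has eigenvalues, and the definition does not say whether the predicted series exist.

\subsection{The accumulation problem}

The question is whether the Kato--Zhislin theorem extends to the excited thresholds: \emph{is every discrete energy level of the ion a limit of resonances of the atom, and if so, how many resonances are there?}

The classical existence results are perturbative or rely on symmetry. Simon \cite{Simon73} treated the electron repulsion in a two-electron ion as a perturbation of relative size $1/Z$; see also \cite[Section XII.6]{RS4}. An embedded eigenvalue of the non-interacting system then persists as a resonance once $Z$ is large, where ``large'' depends on the eigenvalue. This does not yield an infinite series at fixed $Z$, and it does not reach $Z=2$. Alternatively, an excited threshold may be the lowest one in some symmetry sector, and min--max then applies in that sector. For helium this happens only at the second threshold.

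More is known about the spectral theory near a threshold. Perry \cite{Perry} showed that embedded eigenvalues cannot accumulate at a threshold from above. Skibsted and Wang \cite{SkibstedWang} reduced the analysis at a general two-cluster threshold to a one-body problem, and studied threshold states, the resolvent and scattering. The closest counting result that we know is due to Bony, Bruneau and Raikov \cite{BBR}, who found asymptotics for resonances accumulating at the Landau levels of a one-body magnetic Hamiltonian. They count the characteristic values of $I-T(k)/k$, where $T$ is compact and holomorphic near $k=0$ and $T(0)$ is self-adjoint. This structure comes from rapid decay of the potential, whereas in an atom the channels are coupled by terms that decay only like an inverse square.

The difficulty is easy to locate. Eliminating the open channels leaves a hydrogenic operator plus a non-self-adjoint, energy-dependent term. That term is not small, and the levels it perturbs become arbitrarily crowded. One has to show that it cannot absorb them all. In this paper we show that it absorbs a vanishing fraction of them.

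\subsection{Main Result}\label{sec:main}

Fix nuclei at points $a_1,\dots,a_M\in\R^3$, with charges $Z_k>0$ and total charge $Z$. Let $\mathfrak h=L^2(\R^3;\C^2)$. The $n$-electron Hamiltonian
\[
 H_n=\sum_{j=1}^n\Bigl(-\Delta_{x_j}-\sum_{k=1}^M\frac{Z_k}{|x_j-a_k|}\Bigr)+\sum_{i<j}\frac1{|x_i-x_j|}
\]
acts in $\cH_n=\bigwedge^n\mathfrak h$. Put $E_n=\inf\sigma(H_n)$ and $E_0=0$. The HVZ theorem states that $\sigma_{\rm ess}(H_n)=[E_{n-1},\infty)$; see \cite[Section XIII.5]{RS4}. Throughout, we assume that
\begin{equation}\label{eq:hyp}
 N\geq2,\qquad \zeta:=Z-N+1>0,\qquad \tau\in\sigma(H_{N-1}),\quad \tau<E_{N-2},
\end{equation}
and we write $m=\dim\ker(H_{N-1}-\tau)$. By Zhislin's theorem there are infinitely many such $\tau$. All but the lowest lie in the interior of $\sigma_{\rm ess}(H_N)$.

We recall Hunziker's construction \cite{Hunziker}. Choose a smooth vector field $v$ on $\R^3$ which vanishes near the nuclei and satisfies $v(x)=x$ for $|x|\geq R_0$, where $R_0>2\max_k|a_k|$. Let
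\[
 \phi_\theta(x)=x+(e^{i\theta}-1)v(x).
\]
For small imaginary $\theta$, the substitution $x_j\mapsto\phi_\theta(x_j)$ in every variable defines a unitary operator $U_\theta$. The operators $H_n(\theta)=U_\theta H_nU_\theta^{-1}$ extend to a holomorphic family of $m$-sectorial operators on a disc $|\theta|<\theta_0$, with domain $H^2\cap\cH_n$ and $H_n(\theta)^*=H_n(-\bar\theta)$. The differential part has smooth bounded coefficients which differ from those of $-\Delta$ by $O(|\theta|)$, and each Coulomb term is multiplied by a function $1+O(|\theta|)$. Hardy's inequality therefore gives
\begin{equation}\label{eq:formdiff}
 |\jb{(H_n(\theta)-H_n)\psi,\psi'}|\leq C|\theta|\,\|\psi\|_{H^1}\|\psi'\|_{H^1}.
\end{equation}
Moreover, there is a subspace $\mathcal A\subset\cH_N$ of vectors $\psi$ for which $U_\theta\psi$ extends holomorphically to the disc, such that $U_\theta\mathcal A$ is dense for every $\theta$. For $\psi,\psi'\in\mathcal A$ and $\Re z$ sufficiently negative, continuation in $\theta$ gives
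\begin{equation}\label{eq:continuation}
 \jb{(H_N-z)^{-1}\psi,\psi'}=\jb{(H_N(\theta)-z)^{-1}U_\theta\psi,U_{-\bar\theta}\psi'}.
\end{equation}

Now let $\theta>0$ be small. For some $r_\theta>0$, the spectrum of $H_N(\theta)$ in
\[
 \cD_\theta=\{z:\Re z<\tau,\ \Im z>0\}\cup\{\tau+w:0<|w|<r_\theta,\ 0<\arg w<2\pi-2\theta\}
\]
is discrete; Lemma \ref{lem:fredholm} includes a proof. Hence \eqref{eq:continuation} continues meromorphically to $\cD_\theta$, across the real axis to the left of $\tau$. The poles are the \emph{resonances}. The multiplicity of a resonance is the rank of the residue as a sesquilinear form on $\mathcal A$. These notions do not depend on $\theta$. Since $U_{\pm\theta}\mathcal A$ are dense, the resonances in $\cD_\theta$ are exactly the eigenvalues of $H_N(\theta)$ there, with their algebraic multiplicities.

Our main result answers both parts of the accumulation problem.

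\begin{theorem}\label{thm:main}
Assume \eqref{eq:hyp}. Fix $\beta\in(0,\pi)$ and a sufficiently small $r>0$. Let $\mathcal N(\eps)$ be the number of resonances $z$ of $H_N$, counted with multiplicity, such that
\[
 \eps\leq|z-\tau|\leq r,\qquad |\arg(\tau-z)|\leq\beta .
\]
Then
\begin{equation}\label{eq:main}
 \lim_{\eps\to0}\eps^{3/2}\mathcal N(\eps)=\kappa,\qquad\text{where }\kappa=\frac{m\zeta^3}{12}.
\end{equation}
In particular, infinitely many resonances accumulate at $\tau$.
\end{theorem}

The constant $\kappa$ is the one obtained by attaching a hydrogenic electron, with either spin, to each of the $m$ states of the ion. It does not depend on $\beta$. Thus all but a vanishing fraction of the resonances counted in \eqref{eq:main} lie in an arbitrarily thin sector: their widths are small compared with their distance below $\tau$.

\begin{remark}[Real and non-real poles]
Eigenvalues of $H_N$ are real poles of \eqref{eq:continuation}, and they are included in $\mathcal N(\eps)$. One expects the poles near an excited threshold to be non-real unless a symmetry protects them. We do not prove this.
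\end{remark}

\begin{remark}[Scope]
The theorem covers every threshold below the double ionization energy $E_{N-2}$. It makes no claim about higher thresholds, or about negative ions with $\zeta\leq0$.
\end{remark}

\subsection{Route to the Result}

The idea comes from the work of Colbrook and Marletta \cite{CM} on a problem in numerical analysis. They show that truncating the domain of a dissipative Schr\"odinger operator cannot hide its essential spectrum. They do not follow individual eigenvalues. Instead they observe that a self-adjoint comparison operator has more and more eigenvalues in a given window, while the non-self-adjoint difference stays bounded in a Schatten norm. An inequality of Gil' \cite[Lemma 4.1]{CM}, which reverses one of Hansmann \cite{Hansmann}, bounds the number of eigenvalues that can leave the window in terms of that norm.

We apply this reasoning to a window of size $\eps$ next to $\tau$, in which the comparison operator has of order $\eps^{-3/2}$ eigenvalues. The non-self-adjoint difference has two parts. The part due to the other channels is negligible on this scale for each fixed $\theta$. The part due to the distortion of the Coulomb tail is not negligible, but its relative size is $O(\theta)$. Because the resonances do not depend on $\theta$, we can let $\eps\to0$ first and $\theta\to0$ afterwards.

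The inequality of Gil' cannot be quoted directly, since our operators are not compact and depend nonlinearly on the energy. We prove a substitute using perturbation determinants and the Phragm\'en--Lindel\"of principle. This way of comparing spectra goes back to Matsaev \cite{Matsaev} and to Markus and Matsaev \cite{MarkusMatsaev}. The reduction to one electron is of Feshbach--Grushin type, as in \cite{SkibstedWang}, and uses the standard geometric methods of many-body theory \cite[Chapter 3]{CFKS}.

\subsection{Notation and preliminaries}

We write $\jb y=(1+|y|^2)^{1/2}$. The singular values of a compact operator $Y$ are $s_1(Y)\geq s_2(Y)\geq\cdots$, and $\Sp_p$ is the Schatten class. To measure an operator against $t\geq1$ eigenvalues we use the norm
\[
 \|Y\|_{(t)}=\inf\bigl\{t^{-1}\|Y_1\|_{\Sp_1}+t^{-1/2}\|Y_2\|_{\Sp_2}:Y=Y_1+Y_2\bigr\}.
\]
It satisfies $\|YL\|_{(t)}\leq\|Y\|_{(t)}\|L\|$. The regularized determinant $\dett(I+Y)$ is the continuous extension to $\Sp_2$ of $\det(I+Y)e^{-\tr Y}$, and $|\dett(I+Y)|\leq\exp(\frac12\|Y\|_{\Sp_2}^2)$; see \cite[Chapter 9]{SimonTI}.

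A characteristic value of a holomorphic family of Fredholm operators is a point at which the family is not invertible. We use the following properties of the multiplicity of an isolated characteristic value \cite{GohbergSigal}. It is unchanged when the family is multiplied by an invertible holomorphic family, and it is the same for $I-X(z)Y(z)$ and $I-Y(z)X(z)$. For $T-z$ it is the algebraic multiplicity of the eigenvalue. For $I+X(z)$, with $X$ holomorphic in $\Sp_2$, it is the order of the zero of $\dett(I+X(z))$.

Section \ref{sec:schatten} introduces the one-body comparison operator and proves the Schatten bounds. Section \ref{sec:reduction} reduces the $N$-electron problem to a perturbation of that operator. Section \ref{sec:variation} proves the spectral-variation estimate, and Section \ref{sec:counting} deduces Theorem \ref{thm:main}. Section \ref{sec:helium} specializes to helium.

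\section{Schatten class bounds}\label{sec:schatten}

In $\cK=\mathfrak h^m=L^2(\R^3;\C^{2m})$, define
\[
 V=\zeta\jb y^{-1},\qquad A=-\Delta-V,\qquad K=(-\Delta-2V)_-,\qquad B=A+K,
\]
where $L_-=\max(-L,0)$. Thus $A=B-K$, and we shall see that $B$ is non-negative and $K$ is compact. Fix $\alpha\in(0,\pi/8)$ and let
\[
 S_\alpha=\{\lambda\neq0:\alpha<\arg\lambda<2\pi-\alpha\}.
\]
In this section, $C$ depends only on $\alpha$, $\zeta$ and $m$.

\begin{lemma}[The comparison operator]\label{lem:model}
The number of eigenvalues of $A$ below $-\eps$ is $(\kappa+o(1))\eps^{-3/2}$ as $\eps\to0$. Moreover,
\begin{equation}\label{eq:model}
 B\geq V,\qquad B\geq\tfrac12(-\Delta+K),\qquad \|K\|_{(t)}\leq Ct^{-2/3}\quad(t\geq1).
\end{equation}
\end{lemma}

\begin{proof}
For $b>0$, the operator $-b\Delta-\zeta|y|^{-1}$ in $\cK$ has eigenvalues $-\zeta^2/(4bn^2)$ with multiplicities $2mn^2$, $n\geq1$. It therefore has $(b^{-3/2}\kappa+o(1))\eps^{-3/2}$ eigenvalues below $-\eps$. The upper bound for $A$ follows from $V\leq\zeta|y|^{-1}$. For the lower bound, write
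\[
 -(1+\delta)\Delta-\zeta|y|^{-1}=A+\bigl(-\delta\Delta-\zeta(|y|^{-1}-\jb y^{-1})\bigr).
\]
The last potential lies in $L^{3/2}(\R^3)$, so the operator in parentheses has finitely many negative eigenvalues by the Cwikel--Lieb--Rozenblum bound. Apply min--max and let $\delta\to0$.

The first two inequalities in \eqref{eq:model} follow from $-\Delta-2V+K\geq0$. Comparison with $-\Delta-2\zeta|y|^{-1}$ gives $s_j(K)\leq Cj^{-2/3}$. The part of $K$ with $j\leq t$ then has trace norm at most $Ct^{1/3}$, and the rest has Hilbert--Schmidt norm at most $Ct^{-1/6}$.
\end{proof}

\begin{lemma}\label{lem:resolvent}
Let $0\leq\theta\leq\frac12\sin(\alpha/2)$, and let $\lambda\in S_\alpha$ with $|\lambda|\leq1$. Then
\[
 G_\theta(\lambda)=(-\Delta-e^{i\theta}V+K-\lambda)^{-1}
\]
exists, and
\begin{gather}
 \|G_\theta(\lambda)\|\leq C|\lambda|^{-1},\qquad \|G_\theta(\lambda)-G_0(\lambda)\|\leq C\theta|\lambda|^{-1},\label{eq:Gnorm}\\
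 \|\jb y^{-2}G_\theta(\lambda)\|_{\Sp_2}\leq C|\lambda|^{-1/2}.\label{eq:GHS}
\end{gather}
\end{lemma}

\begin{proof}
Put $Q=(B+|\lambda|)^{-1/2}$. Since $|b-\lambda|\geq\sin(\alpha/2)(b+|\lambda|)$ for $b\geq0$, the bounded operator $Q(B-\lambda)Q$ has an inverse of norm at most $1/\sin(\alpha/2)$. Also $\|QVQ\|\leq1$ and $|e^{i\theta}-1|\leq\theta$. By a Neumann series,
\[
 G_\theta=QM_\theta Q,\qquad M_\theta=\bigl(Q(B-\lambda)Q-(e^{i\theta}-1)QVQ\bigr)^{-1},
\]
with $\|M_\theta\|\leq C$ and $\|M_\theta-M_0\|\leq C\theta$. This proves \eqref{eq:Gnorm} and shows that $\|B^{1/2}G_\theta\|\leq C|\lambda|^{-1/2}$. As $V$ and $K$ are bounded, \eqref{eq:model} now gives
\[
 \|VG_\theta\|+\|KG_\theta\|+\|(-\Delta)^{1/2}G_\theta\|\leq C|\lambda|^{-1/2}.
\]
From the definition of $G_\theta$,
\begin{align*}
 \jb y^{-2}G_\theta={}&\bigl[\jb y^{-2}(1-\Delta)^{-1}\bigr]\bigl(I+(e^{i\theta}V-K)G_\theta\bigr)\\
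 &+(1+\lambda)\bigl[\jb y^{-2}(1-\Delta)^{-1}(-\Delta)^{-1/2}\bigr](-\Delta)^{1/2}G_\theta .
\end{align*}
Both operators in square brackets have the form $f(y)g(-i\nabla)$ with $f,g\in L^2(\R^3)$. They are therefore Hilbert--Schmidt, and \eqref{eq:GHS} follows.
\end{proof}

Call $W$ \emph{short range} if it is a holomorphic family of bounded operators in $\cK$, defined near $\lambda=0$, such that
\begin{equation}\label{eq:short}
 \|W(\lambda)u\|\leq C_W\|\jb y^{-2}u\|,\qquad u\in\cK .
\end{equation}
The constant $C_W$ may be arbitrarily large. Given $\theta>0$ and such a $W$, we consider
\begin{equation}\label{eq:F}
 F_\theta(\lambda)=-\Delta-e^{i\theta}V+W(\lambda)-\lambda
\end{equation}
and the Birman--Schwinger operators
\[
 X_\theta(\lambda)=(W(\lambda)-K)G_\theta(\lambda),\qquad X_0(\lambda)=-KG_0(\lambda).
\]
These are holomorphic with values in $\Sp_2$, and
\begin{equation}\label{eq:BS}
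 F_\theta(\lambda)G_\theta(\lambda)=I+X_\theta(\lambda),\qquad (A-\lambda)G_0(\lambda)=I+X_0(\lambda).
\end{equation}
In the next proposition it is essential that $W$ affects only the radius and not the constants.

\begin{proposition}\label{prop:schatten}
Let $0<\theta\leq\frac12\sin(\alpha/2)$ and let $W$ be short range. There is $d=d(\theta,W)\in(0,1)$ such that, for $\lambda\in S_\alpha$ with $|\lambda|\leq d$ and for $t=|\lambda|^{-3/2}$,
\[
 \|X_0(\lambda)\|_{(t)}\leq C,\qquad \|X_\theta(\lambda)-X_0(\lambda)\|_{(t)}\leq C\theta .
\]
If also $\lambda\notin\R$, then
\[
 \|(I+X_0(\lambda))^{-1}-I\|_{(t)}\leq C\frac{|\lambda|}{|\Im\lambda|}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:model}, $\|K\|_{(t)}\leq C|\lambda|$. The first bound follows from \eqref{eq:Gnorm}. The third follows from the identity $(I+X_0)^{-1}-I=K(A-\lambda)^{-1}$ and the self-adjointness of $A$. For the second, \eqref{eq:Gnorm}, \eqref{eq:GHS} and \eqref{eq:short} give
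\[
 \|X_\theta-X_0\|_{(t)}\leq\|K\|_{(t)}\|G_\theta-G_0\|+t^{-1/2}\|WG_\theta\|_{\Sp_2}
 \leq C\theta+CC_W|\lambda|^{1/4}.
\]
Choose $d$ so small that $C_Wd^{1/4}\leq\theta$.
\end{proof}

\section{Reduction to the outer electron}\label{sec:reduction}

We now show that the resonances near $\tau$ are the characteristic values of a family of the form \eqref{eq:F}. Fix $E\in(\tau,E_{N-2})$ such that $(\tau,E]$ contains no spectrum of $H_{N-1}$.

\begin{lemma}\label{lem:ion}
There are $c_0,\rho_0>0$ such that the following statements hold for all sufficiently small $|\theta|$.
\begin{enumerate}
\item[(i)] Let $n\in\{N-1,N\}$. Suppose that $\psi\in H^1\cap\cH_n$ vanishes wherever more than $N-2$ of the variables satisfy $|x_j|<\rho_0$. Then, in the form sense,
\[
 \Re\jb{H_n(\theta)\psi,\psi}\geq E\|\psi\|^2+c_0\|\psi\|_{H^1}^2 .
\]
\item[(ii)] In the half-plane $\Re z\leq E$, the spectrum of $H_{N-1}(\theta)$ consists of the eigenvalues of $H_{N-1}$ there. They are semisimple and have the same multiplicities.
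\item[(iii)] If $H_{N-1}(\theta)\varphi=\tau\varphi$, then $e^{b|x|}\varphi\in H^1$ for some $b>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take smooth functions on $\R^3$ with $b_0^2+b_1^2=1$ and gradients $O(1/\rho_0)$, such that $b_0=1$ for $|x|\leq\rho_0/2$ and $b_0=0$ for $|x|\geq\rho_0$. For $S\subset\{1,\dots,n\}$, put
\[
 \psi_S=\psi\prod_{j\in S}b_0(x_j)\prod_{j\notin S}b_1(x_j).
\]
This function is antisymmetric in the variables indexed by $S$, and it vanishes if $|S|>N-2$. Discard the kinetic and repulsion terms that involve the other variables. Their attraction to the nuclei is $O(1/\rho_0)$, so $\jb{H_n\psi_S,\psi_S}\geq(E_{|S|}-C/\rho_0)\|\psi_S\|^2$. Since $E_k$ is non-increasing in $k$, the IMS localization formula gives
\[
 \jb{H_n\psi,\psi}\geq(E_{N-2}-C/\rho_0)\|\psi\|^2 .
\]
Fix $\rho_0$ so large that $E_{N-2}-C/\rho_0>E$. A convex combination with the bound $\jb{H_n\psi,\psi}\geq\frac12\|\psi\|_{H^1}^2-C\|\psi\|^2$ proves (i) for $\theta=0$. By \eqref{eq:formdiff}, it persists for small $|\theta|$ after halving $c_0$.

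(ii) Remove small discs around the finitely many eigenvalues of $H_{N-1}$ from the half-plane. On the remaining set, $(H_{N-1}-z)^{-1}$ is uniformly bounded from $H^{-1}$ to $H^1$. By \eqref{eq:formdiff}, this set contains no spectrum of $H_{N-1}(\theta)$ when $|\theta|$ is small. The Riesz projection $\Pi_{\tau'}(\theta)$ for the disc around an eigenvalue $\tau'$ is holomorphic in $\theta$ and has constant rank. The identity $(H_{N-1}(\theta)-\tau')\Pi_{\tau'}(\theta)=0$ holds for imaginary $\theta$ by unitary equivalence, and hence for all small $\theta$.

(iii) This is Agmon's argument \cite{Agmon}. Let $\omega=\min\{(e^{b|x|}-C_0)_+,k\}$, where $C_0$ is so large that $\omega=0$ when all $|x_j|<\rho_0$. Then $|\nabla\omega|\leq b(\omega+C_0)$. Test the eigenvalue equation against $\omega^2\varphi$, move one factor $\omega$ across the derivatives, and apply (i) to $\omega\varphi$. This gives
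\[
 c_0\|\omega\varphi\|_{H^1}^2\leq C\|\varphi\nabla\omega\|\bigl(\|\omega\varphi\|_{H^1}+\|\varphi\nabla\omega\|\bigr).
\]
Hence $\|\omega\varphi\|_{H^1}\leq C'b(\|\omega\varphi\|+C_0\|\varphi\|)$, with $C'$ independent of $b$ and $k$. Take $b<1/C'$ and let $k\to\infty$.
\end{proof}

For the rest of the section, fix a small $\theta>0$, on which constants may now depend. Write $\mu=e^{i\theta}$ and $T=H_N(\theta)$. The Riesz projection of $H_{N-1}(\theta)$ at $\tau$ is
\[
 \Pi=\sum_{l=1}^m\jb{\,\cdot\,,\tilde\varphi_l}\varphi_l ,
\]
where the $\varphi_l$ and $\tilde\varphi_l$ are biorthogonal eigenfunctions of $H_{N-1}(\theta)$ and $H_{N-1}(-\theta)$. Lemma \ref{lem:ion}(iii) applies to all of them.

Regard $\cH_N$ as a subspace of $\cH_{N-1}\otimes\mathfrak h$, with variables $x'=(x_1,\dots,x_{N-1})$ and $y=x_N$. On the larger space, the antisymmetrizing projection is
\[
 \cP=\frac1N\Bigl(I-\sum_{j<N}\pi_j\Bigr),
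\]
where $\pi_j$ exchanges the $j$th and $N$th electrons. The differential operator $T$ commutes with these exchanges. Choose a smooth function $0\leq\chi(y)\leq1$ which vanishes for $|y|\leq2R_0$ and equals $1$ for large $|y|$. Define bounded operators $J:\cK\to\cH_N$ and $J':\cH_N\to\cK$ by
\[
 Ju=\sqrt N\,\cP\sum_{l=1}^m\varphi_l\otimes\chi u_l,\qquad
 (J'\Psi)_l(y)=\sqrt N\,\chi(y)\jb{\Psi(\cdot,y),\tilde\varphi_l}.
\]
Finally, let $h=-\mu^{-2}\Delta-\mu^{-1}V$ in $\cK$.

\begin{lemma}\label{lem:channel}
The operators $\Gamma=I-J'J$ and $R=TJ-J(\tau+h)$ satisfy
\begin{equation}\label{eq:channel}
 \|\Gamma u\|+\|Ru\|_{H^{-1}}\leq C\|\jb y^{-2}u\|,\qquad u\in H^2 .
\end{equation}
\end{lemma}

\begin{proof}
By biorthogonality, $J'Ju$ is $\chi^2u$ plus exchange terms. In the term coming from $\pi_j$, the function $u$ is evaluated at $x_j$, which is one of the variables of some $\tilde\varphi_l$. By the Cauchy--Schwarz inequality, its norm is at most $C\|\jb{x_j}^2\tilde\varphi_l\|\,\|\jb y^{-2}u\|$. Since $1-\chi^2$ has compact support, the bound for $\Gamma$ follows.

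On the support of $\chi$ we have
\begin{equation}\label{eq:split}
 T=H_{N-1}(\theta)-\mu^{-2}\Delta_y+\cI,\qquad
 \cI=\sum_{j<N}\frac1{[\phi_\theta(x_j)-\mu y]}-\sum_k\frac{Z_k}{[\mu y-a_k]},
\end{equation}
where $[\xi]=(\xi\cdot\xi)^{1/2}$. There,
\begin{equation}\label{eq:multipole}
 |\cI+\mu^{-1}V|\leq C\frac{\jb{x'}^2}{\jb y^2}\Bigl(1+\sum_{j<N}\frac1{|x_j-y|}\Bigr).
\end{equation}
Indeed, if $\jb{x'}/|y|$ is small, Taylor's formula gives $\cI=-\zeta/(\mu|y|)+O(\jb{x'}|y|^{-2})$. Otherwise $\jb{x'}/\jb y$ is bounded below and we estimate each term separately. By \eqref{eq:multipole}, Hardy's inequality in $x_j$ and Lemma \ref{lem:ion}(iii),
\[
 \|(\cI+\mu^{-1}V)\varphi_l\|_{L^2(dx')}\leq C\jb y^{-2},\qquad y\in\supp\chi .
\]
Now
\[
 Ru=\sqrt N\,\cP\sum_l\bigl((\cI+\mu^{-1}V)\,\varphi_l\otimes\chi u_l-\mu^{-2}\varphi_l\otimes[\Delta,\chi]u_l\bigr).
\]
The first term is bounded in $L^2$ by $C\|\jb y^{-2}u\|$. The second obeys the same bound in $H^{-1}$, because $[\Delta,\chi]$ is a first-order operator with compactly supported coefficients.
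\end{proof}

Adding a multiple of $JJ'$ to $T$ shifts the energy of the $\tau$-channel. The next lemma shows that this removes $\tau$ from the essential spectrum.

\begin{lemma}\label{lem:fredholm}
If $r_\theta$ is sufficiently small, the spectrum of $T$ in $\cD_\theta$ is discrete. For every $c>0$, the operator $T+cJJ'-\tau$ is Fredholm of index zero.
\end{lemma}

\begin{proof}
Let $c\geq0$ and $L=H_{N-1}(\theta)+c\Pi$. We claim that $T+cJJ'-z$ has closed range and finite-dimensional kernel whenever
\begin{equation}\label{eq:ray}
 \Re z<E\qquad\text{and}\qquad z-\mu^{-2}s\notin\sigma(L)\quad\text{for all }s\geq0 .
\end{equation}
By Lemma \ref{lem:ion}(ii), this condition holds when $\Re z<\tau$ and $\Im z>0$. If $c=0$, it holds throughout $\cD_\theta$ for small $r_\theta$, since the finitely many rays $\tau'+e^{-2i\theta}[0,\infty)$ from eigenvalues $\tau'<\tau$ stay away from $\tau$. If $c>0$, it holds at $z=\tau$. The operator is invertible when $\Re z$ is sufficiently negative. The lemma therefore follows from the claim, local constancy of the index and the analytic Fredholm theorem.

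Suppose that the claim fails. Then there are unit vectors $\Psi_k\in H^2\cap\cH_N$ which tend weakly to zero and satisfy $(T+cJJ'-z)\Psi_k\to0$. They are bounded in $H^2$, so they tend to zero in $H^1_{\rm loc}$. Let $0\leq b\leq1$ be smooth, with $b(x)=1$ for $|x|\leq1$ and $b(x)=0$ for $|x|\geq2$. For $\rho\geq\max(\rho_0,1)$, put
\[
 \omega=1-\prod_{i<j}\Bigl(1-\bigl(1-b(x_i/\rho)\bigr)\bigl(1-b(x_j/\rho)\bigr)\Bigr),\qquad
 g=\prod_{j<N}b\bigl(x_j/(2\rho)\bigr).
\]
Constants below do not depend on $\rho$ or $k$.

{\bf (1)} On the support of $\omega$, at least two electrons satisfy $|x_j|\geq\rho$. Hence $\|\omega J\|\leq C/\rho$ by the decay of the $\varphi_l$. Also $\|[T,\omega]\Psi_k\|\leq C/\rho$. Lemma \ref{lem:ion}(i) gives
\begin{equation}\label{eq:twofar}
 \limsup_k\|\omega\Psi_k\|\leq c_0^{-1}\limsup_k\|(T-z)\omega\Psi_k\|\leq C/\rho .
\end{equation}

{\bf (2)} By \eqref{eq:ray} and the sectoriality of $L$, the resolvents $(L+\mu^{-2}s-z)^{-1}$ are bounded uniformly in $s\geq0$. Taking the Fourier transform in $y$, we obtain
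\[
 \|g\chi\Psi_k\|\leq C\|(L-\mu^{-2}\Delta_y-z)g\chi\Psi_k\| .
\]
By \eqref{eq:split}, the vector on the right equals
\[
 g\chi(T+cJJ'-z)\Psi_k+[T,g\chi]\Psi_k-\cI g\chi\Psi_k+c(\Pi g\chi-g\chi JJ')\Psi_k .
\]
The first term tends to zero. In the second, derivatives of $g$ contribute $O(1/\rho)$, while derivatives of $\chi$ give compactly supported terms which tend to zero. The third tends to zero by Hardy's inequality and convergence in $H^1_{\rm loc}$, because $\cI g\to0$ uniformly as $|y|\to\infty$. For the last term, $JJ'=N\cP\chi^2\Pi$ gives
\[
 \Pi g\chi-g\chi JJ'=\chi[\Pi,g]+g\chi(1-\chi^2)\Pi+g\chi\sum_{j<N}\pi_j\chi^2\Pi .
\]
Here $\|[\Pi,g]\|=\|[\Pi,1-g]\|\leq C/\rho$. The other two terms involve the functions $\jb{\Psi_k(\cdot,y),\tilde\varphi_l}$ only on a bounded set; in the exchange terms this is because $g$ confines $x_j$. These functions are bounded in $H^1$ and tend weakly to zero, so they tend to zero in $L^2_{\rm loc}$. Since $g(1-\chi)\Psi_k\to0$, we conclude that
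\begin{equation}\label{eq:onefar}
 \limsup_k\|g\Psi_k\|\leq C/\rho .
\end{equation}

At every point either $\omega=1$, or $g=1$ after relabeling the electrons. By antisymmetry, $1\leq\|\omega\Psi_k\|^2+N\|g\Psi_k\|^2$. For large $\rho$ this contradicts \eqref{eq:twofar} and \eqref{eq:onefar}.
\end{proof}

\begin{proposition}[The effective operator]\label{prop:effective}
For each sufficiently small $\theta>0$ there is a short-range family $W=W_\theta$ with the following property. A point $z\in\cD_\theta$ sufficiently close to $\tau$ is a resonance if and only if $\lambda=e^{2i\theta}(z-\tau)$ is a characteristic value of the family $F_\theta$ in \eqref{eq:F}. The multiplicities agree.
\end{proposition}

\begin{proof}
Take $c=\zeta+1$. Then $\Re(h+c)\geq1$, so $h+c-w$ is invertible for $|w|<1$.

We first arrange that $T+cJJ'-\tau$ is invertible. By Lemma \ref{lem:fredholm}, it becomes invertible after adding a finite-rank operator $c\sum_i\jb{\,\cdot\,,\tilde f_i}f_i$. Invertibility is an open condition, so we may take $f_i,\tilde f_i\in C_c^\infty\cap\cH_N$. Choose smooth orthonormal vectors $e_i\in\cK$ supported in $|y|<R_0$, where $\chi=0$, and replace $J$ and $J'$ by
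\[
 J+\sum_i\jb{\,\cdot\,,e_i}f_i\qquad\text{and}\qquad J'+\sum_i\jb{\,\cdot\,,\tilde f_i}e_i .
\]
This adds exactly $\sum_i\jb{\,\cdot\,,\tilde f_i}f_i$ to $JJ'$. The new terms in $\Gamma u$ and $Ru$ are bounded by the $L^2$ norm of $u$ on a fixed ball, so \eqref{eq:channel} still holds.

Put $w=z-\tau$. The resolvent $\mathcal G(w)=(T+cJJ'-z)^{-1}$ is now holomorphic near $w=0$. Its adjoint maps $L^2$ into $H^2$, so $\mathcal G(w)$ is bounded from $H^{-1}$ to $L^2$, uniformly for small $w$. Since $\mathcal G(w)(T-z)=I-c\,\mathcal G(w)JJ'$, the eigenvalues of $T$ are, with multiplicity, the characteristic values of $I-cJ'\mathcal G(w)J$.

By the definitions of $\Gamma$ and $R$,
\[
 (T+cJJ'-z)J=J(h+c-w)+R-cJ\Gamma .
\]
Applying $cJ'\mathcal G(w)$ and using $J'J=I-\Gamma$, we find
\[
 \bigl(I-cJ'\mathcal G(w)J\bigr)(h+c-w)=h-w+c\Gamma+cJ'\mathcal G(w)(R-cJ\Gamma).
\]
Multiply by $\mu^2$ and put $\lambda=\mu^2w$. The right-hand side becomes $F_\theta(\lambda)$, with
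\[
 W_\theta(\lambda)=c\mu^2\bigl(\Gamma+J'\mathcal G(\mu^{-2}\lambda)(R-cJ\Gamma)\bigr).
\]
This family is short range by \eqref{eq:channel}.
\end{proof}

\section{Spectral Variation}\label{sec:variation}

This section turns the Schatten bounds into a count of characteristic values. The first lemma says that a perturbation which is small in $\|\cdot\|_{(t)}$ cannot increase a determinant by much.

\begin{lemma}\label{lem:det}
For each $M\geq1$ there is a constant $C_M$ with the following property. Let $t\geq1$ and $X,Y\in\Sp_2$, and let $I+X$ be invertible. If
\[
 \|(I+X)^{-1}-I\|_{(t)}\leq M,\qquad \|Y\|_{(t)}\leq\delta\leq M,
\]
then
\[
 \log|\dett(I+X+Y)|\leq\log|\dett(I+X)|+C_M\delta^{1/2}t .
\]
\end{lemma}

\begin{proof}
Constants depend only on $M$. Write $Y=Y_1+Y_2$ with $\|Y_1\|_{\Sp_1}\leq2\delta t$ and $\|Y_2\|_{\Sp_2}\leq2\delta t^{1/2}$. The part of $Y_2$ with singular values above $\frac12$ has trace norm at most $2\|Y_2\|_{\Sp_2}^2$. Moving it into $Y_1$, we obtain
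\[
 \|Y_1\|_{\Sp_1}\leq C\delta t,\qquad \|Y_2\|_{\Sp_2}\leq C\delta t^{1/2},\qquad \|Y_2\|\leq\tfrac12 .
\]
In the same way, $(I+X)^{-1}=I+Q_1+Q_2$, where $\|Q_1\|_{\Sp_1}\leq Ct$, $\|Q_2\|_{\Sp_2}\leq Ct^{1/2}$ and $\|Q_2\|\leq\frac12$. The operator
\[
 L=Y_1+\bigl((I+X)^{-1}-I\bigr)Y=\bigl((I+Q_2)Y_1+Q_2Y_2\bigr)+Q_1Y_1+Q_1Y_2
\]
is trace class, and $I+X+Y=(I+X)(I+Y_2+L)$. Hence
\begin{equation}\label{eq:factor}
 \frac{\dett(I+X+Y)}{\dett(I+X)}=e^{-\tr Y_1}\dett(I+Y_2)\det\bigl(I+(I+Y_2)^{-1}L\bigr).
\end{equation}
This is immediate when $X$ and $Y_2$ are trace class, and follows in general by continuity.

The first two factors in \eqref{eq:factor} have modulus at most $e^{C\delta t}$. By Weyl's inequality, the third has modulus at most $\det(I+2|L|)$. We use the inequality
\[
 \det(I+|L_1+L_2|)\leq\det(I+|L_1|)\det(I+|L_2|)
\]
from \cite{SeilerSimon}, together with $\log(1+s)\leq\min\{s,s^{1/2},s^{2/3}\}$ and H\"older's inequality for Schatten classes. They give
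\begin{align*}
 \log\det(I+2|L|)\leq{}&2\|(I+Q_2)Y_1+Q_2Y_2\|_{\Sp_1}\\
 &+\bigl(2\|Q_1\|_{\Sp_1}\|Y_1\|_{\Sp_1}\bigr)^{1/2}+\bigl(2\|Q_1\|_{\Sp_1}\|Y_2\|_{\Sp_2}\bigr)^{2/3}\\
 \leq{}&C(\delta+\delta^{1/2}+\delta^{2/3})t .
\end{align*}
Since $\delta\leq M$, this proves the lemma.
\end{proof}

An upper bound cannot by itself prevent zeros from disappearing. The next lemma supplies the reverse estimate. It works because the growth exponent $3/2$ exceeds the Phragm\'en--Lindel\"of exponent $4/3$ of the sector.

\begin{lemma}\label{lem:PL}
Let $\delta,\rho_1>0$, and let $f\not\equiv0$ be holomorphic in a connected neighborhood of $\Sigma=\{\nu:|\nu|\geq\rho_1,\ |\arg\nu|\leq3\pi/8\}$. If $\log|f(\nu)|\leq\delta|\nu|^{3/2}$ on $\Sigma$, then
\[
 \max_{\nu\in\Sigma,\ |\nu|=\rho}\log|f(\nu)|\geq-7\delta\rho^{3/2}
\]
for all sufficiently large $\rho$.
\end{lemma}

\begin{proof}
The function $p=\log|f|+6\delta\Re\nu^{3/2}$ is subharmonic. Since $\cos(9\pi/16)<-1/6$, we have $p\leq0$ on the two boundary rays. On the inner arc, $p\leq C_0$ for some $C_0\geq0$. The harmonic function
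\[
 q(\nu)=\bigl(|\nu|^{4/3}-\rho_1^{8/3}|\nu|^{-4/3}\bigr)\cos\bigl(\tfrac43\arg\nu\bigr)
\]
vanishes on $\partial\Sigma$, is positive in the interior, and is at most $|\nu|^{4/3}$.

If the conclusion fails at radius $\rho$, then $p\leq-\delta\rho^{3/2}$ on the arc $|\nu|=\rho$. The maximum principle then gives
\[
 p+\delta\rho^{1/6}q\leq C_0\qquad\text{on }\Sigma\cap\{|\nu|\leq\rho\}.
\]
If this happened for arbitrarily large $\rho$, we would have $p=-\infty$ in the interior of $\Sigma$, that is, $f\equiv0$.
\end{proof}

For each small $\theta>0$, take the family $W_\theta$ from Proposition \ref{prop:effective} and put
\[
 D_\theta(\lambda)=\dett(I+X_\theta(\lambda)),\qquad D_0(\lambda)=\dett(I+X_0(\lambda)).
\]
We consider these functions for $\lambda\in S_\alpha$ with $|\lambda|\leq d_\theta$, where $d_\theta<1$ is small enough for both Propositions \ref{prop:schatten} and \ref{prop:effective}. By \eqref{eq:BS}, the zeros of $D_0$ are the eigenvalues of $A$, and those of $D_\theta$ are the numbers $e^{2i\theta}(z-\tau)$, where $z$ is a resonance. Multiplicities agree in both cases. In particular, $D_\theta\not\equiv0$ by Lemma \ref{lem:fredholm}.

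Let $\varrho$ be the measure on $(-\infty,0)$ defined by
\[
 \varrho((-\infty,-s])=\kappa s^{-3/2},\qquad s>0 .
\]

\begin{proposition}\label{prop:variation}
There are numbers $\eps_\theta\in(0,\theta d_\theta]$ such that, whenever $\theta_k\to0$ and $0<\eps_k\leq\eps_{\theta_k}$,
\[
 \eps_k^{3/2}\sum_{D_{\theta_k}(\lambda)=0}\psi(\lambda/\eps_k)\longrightarrow\int\psi\,d\varrho
 \qquad\text{for every }\psi\in C_c(S_\alpha).
\]
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:det} with $t=|\lambda|^{-3/2}$ and the bounds of Proposition \ref{prop:schatten}. Taking $X=0$ gives
\begin{equation}\label{eq:upper}
 \log|D_\theta(\lambda)|\leq C|\lambda|^{-3/2},\qquad \log|D_0(\lambda)|\leq C|\lambda|^{-3/2}.
\end{equation}
Next let $s>0$ and $|\Im\lambda|\geq s|\lambda|$. Taking $X=X_0$, first with $Y=-X_0$ and then with $Y=X_\theta-X_0$, gives
\begin{equation}\label{eq:compare}
 \log|D_0(\lambda)|\geq-C_s|\lambda|^{-3/2},\qquad
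 \log\Bigl|\frac{D_\theta(\lambda)}{D_0(\lambda)}\Bigr|\leq C_s\theta^{1/2}|\lambda|^{-3/2}.
\end{equation}
None of these constants depends on $\theta$.

Let $S^\pm=S_\alpha\cap\{\pm\Im\lambda>0\}$. Since $\alpha<\pi/8$, the arcs
\[
 \gamma^\pm=\{\pm ie^{i\vartheta}:|\vartheta|\leq3\pi/8\}
\]
are compact subsets of $S^\pm$. As $A$ is self-adjoint, $D_0$ has no zeros in $S^\pm$. By \eqref{eq:compare}, we may apply Lemma \ref{lem:PL} to $D_\theta/D_0$ in the variable $\nu=\pm i/\lambda$. We obtain $\eps_\theta\in(0,\theta d_\theta]$ such that
\begin{equation}\label{eq:touch}
 \max_{\lambda\in\gamma^\pm}\ \eps^{3/2}\log\Bigl|\frac{D_\theta(\eps\lambda)}{D_0(\eps\lambda)}\Bigr|\geq-C\theta^{1/2},\qquad 0<\eps\leq\eps_\theta,
\end{equation}
for both signs, with $C$ independent of $\theta$.

Now define the subharmonic functions
\[
 p_k(\lambda)=\eps_k^{3/2}\log|D_{\theta_k}(\eps_k\lambda)|,\qquad q_k(\lambda)=\eps_k^{3/2}\log|D_0(\eps_k\lambda)| .
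\]
Their domains contain $S_\alpha\cap\{|\lambda|<1/\theta_k\}$ and so exhaust $S_\alpha$. We use the following compactness theorem \cite[Theorem 4.1.9]{Hormander}. Suppose that a sequence of subharmonic functions $f_k$ on a connected open set is locally uniformly bounded above and does not tend locally uniformly to $-\infty$. Then a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $f$. Along any such subsequence, $\limsup_k\max_\gamma f_k\leq\max_\gamma f$ for every compact set $\gamma$.

By \eqref{eq:upper}, \eqref{eq:compare} and \eqref{eq:touch}, the theorem applies to every subsequence of $(p_k)$ and of $(q_k)$. Pass to a subsequence along which $p_k\to p$ and $q_k\to q$ in $L^1_{\rm loc}(S_\alpha)$. On $S^\pm$ the functions $q_k$ and $q$ are harmonic, so $p_k-q_k$ and $p-q$ are subharmonic. By \eqref{eq:compare} we have $p-q\leq0$ on $S^\pm$, and by \eqref{eq:touch} we have $\max_{\gamma^\pm}(p-q)\geq0$. The maximum principle gives $p=q$ on $S^+\cup S^-$, and hence almost everywhere in $S_\alpha$.

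It follows that $p_k-q_k\to0$ in $L^1_{\rm loc}(S_\alpha)$ along the whole sequence, and so $\Delta p_k-\Delta q_k\to0$ as distributions. The measures $(2\pi)^{-1}\Delta p_k$ and $(2\pi)^{-1}\Delta q_k$ are the rescaled counting measures of the zeros of $D_{\theta_k}$ and $D_0$. The second converges to $\varrho$ by Lemma \ref{lem:model}, and therefore so does the first. Since the measures are positive, the convergence holds against every $\psi\in C_c(S_\alpha)$.
\end{proof}

\section{Counting the Resonances}\label{sec:counting}

It remains to remove the auxiliary angle and to add up the contributions of the different scales. Sums over $z$ run over the resonances, repeated according to multiplicity.

\begin{proposition}[Scaling limit]\label{prop:scaling}
For every $\psi\in C_c(\C\setminus[0,\infty))$,
\[
 \lim_{\eps\to0}\eps^{3/2}\sum_z\psi\Bigl(\frac{z-\tau}\eps\Bigr)=\int\psi\,d\varrho .
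\]
\end{proposition}

\begin{proof}
Choose $\alpha\in(0,\pi/8)$ such that $\supp\psi\subset S_\alpha$. It suffices to show that every sequence of values $\eps\to0$ has a subsequence along which the limit holds. For large $k$, put $\theta_k=1/k$, and select a subsequence $(\eps_k)$ with $\eps_k\leq\eps_{\theta_k}$. The resonances do not depend on the angle used to uncover them. Hence, for large $k$,
\[
 \sum_z\psi\Bigl(\frac{z-\tau}{\eps_k}\Bigr)=\sum_{D_{\theta_k}(\lambda)=0}\psi\bigl(e^{-2i\theta_k}\lambda/\eps_k\bigr).
\]
The functions $\psi(e^{-2i\theta_k}\,\cdot\,)$ converge uniformly to $\psi$, and their supports eventually lie in a fixed compact subset of $S_\alpha$. The result follows from Proposition \ref{prop:variation}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a small $\theta>0$ with $2\theta<\pi-\beta$, and let $r<r_\theta$. The region in the theorem is then a compact subset of $\cD_\theta$, so $\mathcal N(\eps)$ is finite. The set
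\[
 \{w:1\leq|w|<2,\ |\arg(-w)|\leq\beta\}
\]
is relatively compact in $\C\setminus[0,\infty)$, and its boundary has $\varrho$-measure zero. Proposition \ref{prop:scaling} therefore gives
\[
 \mathcal N(\eps)-\mathcal N(2\eps)=\bigl(\kappa(1-2^{-3/2})+o(1)\bigr)\eps^{-3/2},\qquad \eps\to0 .
\]
Given $\eta>0$, choose $\eps_0$ such that the $o(1)$ term is at most $\eta$ in modulus for $\eps\leq\eps_0$. Sum over the scales $\eps,2\eps,4\eps,\dots$ that do not exceed $\eps_0$. At most $\mathcal N(\eps_0)$ resonances are left out, so
\[
 \limsup_{\eps\to0}\bigl|\eps^{3/2}\mathcal N(\eps)-\kappa\bigr|\leq\frac\eta{1-2^{-3/2}} .
\]
Letting $\eta\to0$ proves \eqref{eq:main}.
\end{proof}

\section{Example: Helium}\label{sec:helium}

\subsection{The series}

For helium, $N=Z=2$ and
\[
 H_2=-\Delta_{x_1}-\Delta_{x_2}-\frac2{|x_1|}-\frac2{|x_2|}+\frac1{|x_1-x_2|}.
\]
The ion has levels $\tau_n=-1/n^2$ with multiplicities $2n^2$, and $\sigma_{\rm ess}(H_2)=[-1,\infty)$. Theorem \ref{thm:main} applies to every $\tau_n$, with $\zeta=1$, and gives
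\[
 \mathcal N(\eps)\sim\frac{n^2}6\,\eps^{-3/2},\qquad n=1,2,3,\dots .
\]
For $n=1$ this counts Kato's bound states. For $n=2$ it includes the bound states of unnatural parity, for which $\tau_2$ is the lowest accessible threshold. For $n\geq3$, every sector of given spin, angular momentum and parity has continuous spectrum below $\tau_n$, so min--max produces none of the points counted. Since $\tau_n\to0$, the double ionization energy of helium is also a limit of resonances.

\subsection{Why all angular momenta are counted together}

In a sector of fixed total angular momentum, the comparison operator has only of order $\eps^{-1/2}$ eigenvalues below $-\eps$. The reverse estimate fails at this rate of growth. To see this, put $\nu=(-\lambda)^{-1/2}$. The function $\sin\pi\nu$ vanishes along the series $\lambda=-1/n^2$. The function $e^{i\pi\nu}$ has no zeros, although
\[
 |e^{i\pi\nu}|\leq3|\sin\pi\nu|\qquad\text{for }|\Im\nu|\geq1 .
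\]
An upper bound such as \eqref{eq:compare} therefore cannot exclude complete absorption of a single series, and we make no claim about an individual sector. It is the hydrogenic degeneracy that raises the exponent from $1/2$ to $3/2$ and makes Lemma \ref{lem:PL} available. This corresponds to the requirement in \cite{CM} that the Schatten exponent exceed one.

\section{Conclusion}

We have extended the Kato--Zhislin theorem from the first ionization threshold to every threshold below the double ionization energy. For any neutral atom, neutral molecule or positive ion with fixed nuclei, resonances accumulate at each such threshold, and their counting function has the hydrogenic leading term $\frac1{12}m\zeta^3\eps^{-3/2}$.

The proof needs very little information about the open channels. They enter through an operator $W_\theta$ of which we know only that it is holomorphic and decays like an inverse square. Its size does not matter, because the comparison operator has more eigenvalues near the threshold than such a perturbation can remove. Two finer questions remain open: whether the poles are non-real when no symmetry protects them, and whether each angular momentum sector of an atom contains an infinite series.

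\end{document}
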